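\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\W}{\mathbb W}
\newcommand{\w}{\mathbf w}
\newcommand{\bg}{\mathbf g}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bi}{\mathbf i}
\newcommand{\mm}{\mathbf m}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
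\newcommand{\tm}{\mathsf t}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\var}{\mathrm{var}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sig}{Sig}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[H\"ormander's theorem for symmetric diffusions]{H\"ormander's theorem for the rough paths of arbitrary symmetric diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the diffusion of any strongly local quasi-regular Dirichlet form, and let $f$ be an $\R^d$-valued function of locally finite energy whose carr\'e du champ matrix is almost everywhere invertible. We prove that, under the parabolic H\"ormander condition, the solution of a rough differential equation driven by $f(X)$ has a density at each fixed positive time, for almost every starting point of $X$. No ellipticity bound, regularity of coefficients or heat kernel is assumed, and $X$ may be infinite-dimensional. One special case answers a question of Chevyrev--Ogrodnik, and another is a conditional form of the energy image density theorem conjectured by Bouleau--Hirsch. We prove the same result for continuous semimartingales with stationary increments. Both results follow from a criterion of Kakutani type.
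\end{abstract}

\maketitle

\section{Introduction}

Let $\EE$ be a strongly local, quasi-regular, symmetric Dirichlet form on $L^2(E,m)$, let $X$ be its diffusion, and let $f=(f^1,\ldots,f^d)$ be locally in the domain of $\EE$; see~\cite{FOT,MR}. Denote by $\Gamma(f)$ the carr\'e du champ matrix of $f$. The model case is
\begin{equation}\label{eq:model}
\EE(u,u)=\int_{\R^d}\br{a\nabla u,\nabla u}\,dx\;,\qquad f(x)=x\;,\qquad \Gamma(f)=2a\;.
\end{equation}
The process $f(X)$ is usually not a semimartingale, but the Stratonovich calculus of Nakao~\cite{Nakao} and Lyons--Zheng~\cite{LZ} provides it with a canonical rough path lift $\w$. Such lifts are studied in~\cite{LS,BHL,FV08}. We can therefore solve
\begin{equation}\label{eq:RDE}
dY_t=V_0(t,Y_t)\,dt+\sum_{i=1}^dV_i(t,Y_t)\,d\w^i_t\;,\qquad Y_0=y_0\in\R^e\;,
\end{equation}
and ask whether H\"ormander's bracket condition forces $Y_T$ to have a density.

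For Brownian motion the answer is H\"ormander's theorem~\cite{Hor}, and for a large class of Gaussian rough paths it was obtained by Malliavin calculus in~\cite{CF,CHLT}. Chevyrev--Ogrodnik~\cite{CO} considered the Markovian rough paths of~\cite{FV08}, which come from uniformly subelliptic forms with measurable coefficients. For equations without drift they obtained a density by analysing the Dirichlet form of the pair $(X,Y)$. This requires a rank condition which is stronger than H\"ormander's, and they left open whether H\"ormander's condition is enough. Yang~\cite{Yang} later obtained smooth densities under H\"ormander's condition, with regularity and non-degeneracy assumptions on the generator of $X$. Related analytic results for hypoelliptic equations with measurable, uniformly elliptic coefficients can be found in~\cite{DH,ADGLMR,LMMNSZ}.

For a general Dirichlet form, even the equation $dY=dw$ is delicate. Bouleau--Hirsch~\cite{BH} conjectured in 1986 that the image under $f$ of $\mathbf 1\{\det\Gamma(f)>0\}\,m$ is always absolutely continuous. This energy image density conjecture was recently proved by Eriksson-Bique--Murugan~\cite{EBM}, using the structure theorem of De~Philippis--Rindler~\cite{DPR}.

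Our main result (Theorem~\ref{thm:main}) is that H\"ormander's theorem holds in the same generality. For each $T>0$ and $m$-a.e.\ $x\in E$, simultaneously for all smooth $V_0,\ldots,V_d$ and all $y_0$, the law of $Y_T$ under $\PP^x$ is absolutely continuous on the event
\[
\{\det\Gamma(f)(X_T)>0\}\cap\{\text{the parabolic H\"ormander condition holds at }(T,Y_T)\}\;.
\]
This covers~\eqref{eq:model} with $a,a^{-1}\in L^1_{\mathrm{loc}}$. It also covers finite-dimensional functionals of infinite-dimensional reversible diffusions with measurable coefficients, whose transition probabilities may be singular. For the rough paths of~\cite{FV08} it holds for every $x$, which answers the question in~\cite{CO} and allows for a drift (Corollary~\ref{cor:FV}). Taking $V_i=\partial_i$ and integrating over $x$ gives a new proof of the energy image density theorem for quasi-regular forms (Corollary~\ref{cor:EID}).

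Our second result (Theorem~\ref{thm:semi}) needs neither reversibility nor the Markov property. It gives the same conclusion for continuous semimartingales with stationary increments and integrable characteristics, whose covariance may be any measurable functional of the past. Stationarity cannot be dropped: Fabes--Kenig~\cite{FK} constructed diffusions with continuous, uniformly elliptic, time-dependent coefficients whose law at a given time is singular.

The proof starts from the idea of freezing the covariance of the noise shortly before time $T$, which is due to Fournier--Printems~\cite{FP} and was developed in~\cite{DR,BC}. Those works need a modulus of continuity, which makes the errors summable over dyadic scales. We have no modulus, and we show instead that \emph{square}-summable errors suffice (Theorem~\ref{thm:criterion}). This is in the spirit of Kakutani's theorem~\cite{Kak} and of the square function criteria in~\cite{FKP,ATT}. As in~\cite{DPR,DMMPR}, positivity is combined with an argument of Calder\'on--Zygmund type. We then show that stationarity makes the errors square-summable. For symmetric diffusions the main step is an energy inequality across scales for the second level of the conditional expected signature (Lemma~\ref{lem:level2}).

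Our results are qualitative, and we prove no bounds on the density. We also impose the bracket condition at the end point, and do not claim that it suffices at the starting point, as it does for Brownian motion.

\subsection{Notation}\label{subsec:notation}

A rough path $\w=(w,\W)$ is continuous, weakly geometric, and of finite $5/2$-variation on compact intervals; see~\cite{FV10}. We set $|\w_{s,t}|=|w_{s,t}|+|\W_{s,t}|^{1/2}$ and write $\|\w\|_{\var;[s,t]}$ for the homogeneous $5/2$-variation norm. The symmetric part of a matrix $a$ is $\Sym a$. The symbol $\lesssim$ hides constants that do not depend on the scale.

The maps $V_i\colon\R\times\R^e\to\R^e$ are smooth, and~\eqref{eq:RDE} is solved up to explosion. Let $\HH_T$ be the open set of $y\in\R^e$ such that the Lie algebra generated by $\partial_t+V_0,V_1,\ldots,V_d$ spans $\R^{1+e}$ at $(T,y)$.

\begin{definition}
A random rough path $\w$ has the \emph{H\"ormander property} at time $T$ on an event $\cA$ if, for all $e$, $V_0,\ldots,V_d$, $y_0$, and all Lebesgue null Borel sets $D\subset\R^e$,
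\[
\PP\big[\cA\cap\{Y\text{ exists on }[0,T]\text{ and }Y_T\in D\cap\HH_T\}\big]=0\;.
\]
\end{definition}

For $N\ge2$, let $\mathfrak g$ be the free Lie algebra on $U_0,\ldots,U_d$ modulo the terms of degree greater than $N$, where $U_0$ has degree $2$ and the other generators have degree $1$. Let $G=\exp\mathfrak g$, with exponential coordinates, Lebesgue measure, dilations $\delta_r$, and a symmetric homogeneous norm $|g|$. Set $\br g=1+|g|$. We regard the $U_i$ as left-invariant vector fields. For a word $\bi=i_1\cdots i_n$, we write $U_\bi=U_{i_1}\cdots U_{i_n}$, and $g^{\bi}$ for the coefficient of $\bi$ in the tensor expansion of $g$. The map $\tm(g)=g^0$ is a homomorphism onto $\R$. Its kernel is denoted by $H$, and the homogeneous dimension of $H$ by $Q$. For $a\in\R^{d\times d}$ and $F\in C^\infty(G)$, set
\[
L^a=U_0+\sum_{i,l=1}^da^{il}U_iU_l\;,\qquad
\|F\|_{(p)}=\max_{\mathrm{length}(\bi)\le3N}\ \sup_{g\in G}\ \br g^{-p}|U_\bi F(g)|\;.
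\]
Finally, $\Sig_{s,t}\in G$ is the signature of $u\mapsto(u,\w_u)$ over $[s,t]$. By Lyons' extension theorem, $|\Sig_{s,t}|\lesssim|t-s|^{1/2}+\|\w\|_{\var;[s,t]}$.

\section{A criterion for absolute continuity}

\subsection{Free vector fields}\label{subsec:free}

We begin with some deterministic facts. Fix $T>0$ and $y_*\in\HH_T$, and choose $N\geq 2$ such that the brackets of degree at most $N$ span at $(T,y_*)$. We use the Rothschild--Stein lifting theorem~\cite{RS}, in the weighted form proved in~\cite[\S1.2]{BBP}. It gives smooth vector fields $\tilde V_0,\ldots,\tilde V_d$ near a point $z_*=(T,y_*,0)\in\R^{\dim G}$, which project to $\partial_t+V_0,V_1,\ldots,V_d$, such that $u\mapsto\tilde V_u(z_*)$ is a linear isomorphism of $\mathfrak g$ onto $\R^{\dim G}$. Here $\tilde V_u$ is obtained by substituting $\tilde V_i$ for $U_i$ in $u$. We multiply $\tilde V_0-\partial_t,\tilde V_1,\ldots,\tilde V_d$ by a cut-off function, so that all the fields are globally defined and bounded with all derivatives.

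Write $z\cdot g=\exp(\tilde V_{\log g})z$. If $\tm(z)$ denotes the first coordinate of $z$, then $\tm(z\cdot g)=\tm(z)+\tm(g)$. For smooth $\phi$ with bounded derivatives, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\phi(z\cdot g)=\sum_{\deg\bi\le N}g^\bi\,\tilde V_\bi\phi(z)+O(|g|^{N+1})\;,\qquad|g|\le1\;.
\end{equation}
Suppose that $dZ=\tilde V_0(Z)dt+\sum_i\tilde V_i(Z)d\w^i$. Comparing~\eqref{eq:taylor} with the step-$N$ Euler estimate~\cite[Cor.~10.15]{FV10}, we obtain
\begin{equation}\label{eq:euler}
|Z_t-Z_s\cdot\Sig_{s,t}|\lesssim\big(|t-s|^{1/2}+\|\w\|_{\var;[s,t]}\big)^{N+1}
\end{equation}
whenever the right-hand side is small.

Let $O'$ be a small ball around $z_*$ on which the cut-off equals one. By the inverse function theorem, the relation $z'=z\cdot\Theta(z,z')$ defines a smooth map $\Theta$ from $O'\times O'$ to a neighbourhood of $1\in G$. Let $O$ be the concentric ball with a third of the radius.

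\begin{lemma}\label{lem:group}
For $z\in O'$, $g_1,g_2,g_3\in G$ near $1$, and small $v\in\R^{\dim G}$, let
\[
\Xi=\log\Theta\big(z\cdot g_1,(z\cdot g_2+v)\cdot g_3\big)-\log(g_1^{-1}g_2g_3)\;.
\]
If $|g_1|,|g_2|,|g_3|\le s$ and $|v|\le s^{N+1}$, then $|\Xi|\lesssim s^{N+1}$, and the derivative of $\Xi$ in a coordinate of $\log g_3$ of degree $l$ is $O(s^{N+1-l})$.
\end{lemma}

\begin{proof}
By~\eqref{eq:taylor}, both $(z\cdot g_2+v)\cdot g_3$ and $(z\cdot g_1)\cdot(g_1^{-1}g_2g_3)$ are within $O(s^{N+1})$ of $z\cdot(g_2g_3)$. This gives the first bound. If we assign degree $N+1$ to $v$, it follows that the smooth function $\Xi$ is a finite sum of monomials of degree at least $N+1$ multiplied by smooth functions. The second bound follows by differentiating.
\end{proof}

Let $\Sigma=\{z:\tm(z)=T\}$, with Lebesgue measure $|\cdot|$. Let $\Sigma_0$ be its intersection with the closed ball around $z_*$ of twice the radius of $O$. On $\Sigma\cap O'$ put $\rho(z,z')=|\Theta(z,z')|$. This function is symmetric and, by Lemma~\ref{lem:group}, satisfies the triangle inequality up to a constant. Its open balls satisfy $|B(z,r)|\asymp r^Q$ for $z\in\Sigma_0$ and small $r$. For $\psi\in L^1(H)$, let $[\psi]_{z,r}$ be the signed measure on $\Sigma$ given by
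\[
\int\phi\,d[\psi]_{z,r}=\int_H\phi(z\cdot\delta_rh)\,\psi(h)\,dh\;.
\]

\subsection{Sums of molecules}

A \emph{molecule of size} $\epsilon$ is a function $\psi\in C^1(H)$ with
\[
\int_H\psi=0\;,\qquad|\psi(h)|+|\nabla\psi(h)|\le\epsilon\br h^{-Q-N-1}\;.
\]
An \emph{atom at} $(z,r)$ is a function $\alpha$ on $\Sigma$ which vanishes outside $B(z,r)$, has integral zero, and satisfies $|\alpha|\le r^{-Q}$ and $|\alpha(y)-\alpha(y')|\le r^{-Q-1}\rho(y,y')$ on $\Sigma\cap O'$. We fix a smooth function $\chi\colon H\to[0,1]$ which is supported in $\{|h|<1\}$ and equals one on $\{|h|\le1/2\}$.

\begin{lemma}\label{lem:atoms}
There is a constant $C$ with the following property. For all large $k$, all $z\in\Sigma_0$, and all molecules $\psi$ of size $\epsilon$, there are atoms $\alpha_i$ at $(z,2^{i-k})$, depending measurably on the data, such that
\[
\Big\|[\psi]_{z,2^{-k}}-C\epsilon\sum_{0\le i\le k/2}2^{-i}\alpha_i\Big\|_\TV\le C\epsilon2^{-k/2}\;.
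\]
\end{lemma}

\begin{proof}
Let $\chi_i=\chi\circ\delta_{2^{-i}}$ and $c_i=\int\chi_i\psi/\int\chi_i$. Since $\int\psi=0$, we have $|c_i|\lesssim\epsilon2^{-i(Q+N+1)}$. Put $\psi_i=\chi_i(\psi-c_i)$ and $\psi_{-1}=0$. Then $\|\psi-\psi_i\|_{L^1}\lesssim\epsilon2^{-i}$. The function $2^{iQ}(\psi_i-\psi_{i-1})\circ\delta_{2^i}$ has integral zero, support in $\{|h|<1\}$, and $C^1$ norm $O(\epsilon2^{-i})$.

It remains to check that if $\phi$ has integral zero, support in $\{|h|<1\}$, and $C^1$ norm one, then $[\phi]_{z,r}$ is a bounded multiple of an atom. Its density is $r^{-Q}\phi(\delta_{1/r}\Theta(z,y))$ times a smooth Jacobian, so only the Lipschitz bound needs proof. Let $y=z\cdot g_2$ and $y'=y\cdot g_3$ with $|g_2|,|g_3|\le r$. Apply Lemma~\ref{lem:group} with $g_1=1$ and $v=0$. Since $\Xi$ vanishes at $g_3=1$, the derivative bound gives $|\Xi|\lesssim r^N|g_3|$. Hence the Euclidean distance between $\delta_{1/r}\Theta(z,y)$ and $\delta_{1/r}\Theta(z,y')$ is $O(|g_3|/r)$, as required.
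\end{proof}

The next proposition is the reason why square-summability is enough.

\begin{proposition}\label{prop:CZ}
For all large $k$, let $z_k\in\Sigma_0$ be a random point and $\psi_k$ a random molecule of size $\epsilon_k$, defined on an event $\Omega_k$. Let $\mu_k$ be finite positive measures on $\Sigma$ which converge weakly to $\mu$, and whose singular parts have mass tending to zero. Suppose that
\begin{equation}\label{eq:CZ1}
\sum_k\E[\mathbf 1_{\Omega_k}\epsilon_k^2]<\infty\;,\qquad
\sum_k\big\|\mu_{k+1}-\mu_k-\E\big[\mathbf 1_{\Omega_k}[\psi_k]_{z_k,2^{-k}}\big]\big\|_\TV<\infty\;.
\end{equation}
Suppose also that there are a finite measure $\omega$ and a constant $C$ such that
\begin{equation}\label{eq:CZ2}
\PP[\Omega_k\cap\{z_k\in B(z,r)\}]\le\omega(B(z,Cr))\qquad\text{for all }z\in\Sigma_0\;,\ r\ge2^{-k}\;.
\end{equation}
Then $\mu$ is absolutely continuous.
\end{proposition}

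\begin{proof}
Let $n<n'$ be large. In this proof, $o(1)$ denotes quantities which tend to zero as $n\to\infty$, uniformly in $n'$ and in the parameter $\lambda$ below. Apply Lemma~\ref{lem:atoms} for $n\le k<n'$, and collect the atoms according to $j=k-i\ge n/2$. This gives
\[
\Big\|\mu_{n'}-\mu_n-\sum_j\int c\,\alpha\,d\pi_j\Big\|_\TV=o(1)\;,\qquad\sum_j\int c^2\,d\pi_j=o(1)\;.
\]
Here $\pi_j$ is the sum of the measures $2^{-i}\PP|_{\Omega_{j+i}}$ on a disjoint union, $c$ is a constant multiple of $\epsilon_{j+i}$, and $\alpha$ is an atom at $(z,2^{-j})$ with $z=z_{j+i}$.

Let $\alpha,\alpha'$ be atoms at $(z,2^{-j})$ and $(z',2^{-j'})$, with $j\le j'$. Since $\alpha$ is Lipschitz and $\alpha'$ has integral zero,
\begin{equation}\label{eq:gram}
\Big|\int\alpha\alpha'\Big|\lesssim2^{j-j'}\,2^{jQ}\,\mathbf 1\{\rho(z,z')<C_12^{-j}\}\;.
\end{equation}
Fix a constant $C_2$ much larger than $C_1$ and $C$, and let $\lambda>0$. Call an atom at $(z,2^{-j})$ \emph{good} if $\omega(B(z,C_22^{-j}))\le\lambda2^{-jQ}$, and \emph{bad} otherwise. Let $u_j$ be the part of $\int c\,\alpha\,d\pi_j$ coming from good atoms.

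For a fixed good $\alpha$, the indicator in~\eqref{eq:gram} has $\pi_{j'}$-integral at most $2\lambda2^{-jQ}$, by~\eqref{eq:CZ2}. For fixed $\alpha'$, its $\pi_j$-integral over good atoms satisfies the same bound, because all the centres involved lie within distance $O(2^{-j})$ of any one of them. Schur's test therefore gives
\[
\Big|\int u_ju_{j'}\Big|\lesssim\lambda2^{j-j'}\|c\|_{L^2(\pi_j)}\|c\|_{L^2(\pi_{j'})}\;,
\qquad\text{and so}\qquad
\Big\|\sum_ju_j\Big\|_{L^2}^2=\lambda\,o(1)\;.
\]

Let $D\subset\Sigma$ be a null set. By the Vitali covering lemma, the union of the balls $B(z,C_22^{-j})$ of all bad atoms has measure $O(1/\lambda)$. Choose an open set $\mathcal U$ which contains this union and $D$, and has $|\mathcal U|\lesssim1/\lambda$. Every bad atom has integral zero over $\mathcal U$. Hence
\[
\mu_{n'}(\mathcal U)\le\mu_n(\mathcal U)+|\mathcal U|^{1/2}\Big\|\sum_ju_j\Big\|_{L^2}+o(1)=\mu_n(\mathcal U)+o(1)\;.
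\]
Since badness depends only on $(z,j)$, the set $\mathcal U$ can be chosen independently of $n'$. Letting $n'\to\infty$ gives $\mu(D)\le\mu_n(\mathcal U)+o(1)$. Now let $\lambda\to\infty$, and then $n\to\infty$.
\end{proof}

\subsection{Frozen kernels}

Let $\mathcal M$ be the set of $a\in\R^{d\times d}$ for which $\Sym a$ is positive definite. For $a\in\mathcal M$, let $\bb^a$ be the diffusion on $G$ with generator $L^a$, started from $1$. Put $\be=\exp U_0$. The following consequence of H\"ormander's theorem is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:kernel}
If $\tm(g)<1$, then $\be^{-1}g\,\bb^a_{1-\tm(g)}$ has a density $K^a(g,\cdot)$ on $H$. It is smooth in $(a,g,h)$ and satisfies $L^aK^a(\cdot,h)=0$. For every $p$ and every word $\bi$, the function $U_\bi K^a(\cdot,h)(g)$ and its derivatives of order at most one in each of $a$ and $h$ are bounded by a multiple of
\[
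\br h^N\br{g^{-1}\be h}^{-p}\lesssim\br g^p\br h^{N-p}\;,
\]
uniformly for $0\le\tm(g)\le15/16$ and for $a$ in compact subsets of $\mathcal M$.
\end{lemma}

For $\tm(z)<T$, let $\nu^a_z$ be the law of $z\cdot\bb^a_{T-\tm(z)}$, a probability measure on $\Sigma$. Let $\bar z=z\cdot\exp((T-\tm(z))U_0)\in\Sigma$. Set $\kappa=1/(4N+3)$.

\begin{lemma}\label{lem:transport}
Let $r$ be small, $z\in O$, $\tm(z)=T-r^2$, $0\le\tm(g)\le15/16$, and $\tm(z')=\tm(z)+r^2\tm(g)$. If $|g|\le r^{-\kappa}$ and $|z'-z\cdot\delta_rg|\le r^{(1-\kappa)(N+1)}$, then
\[
\big\|\nu^a_{z'}-[K^a(g,\cdot)]_{\bar z,r}\big\|_\TV\lesssim r^\kappa\;,
\]
uniformly for $a$ in compact subsets of $\mathcal M$.
\end{lemma}

\begin{proof}
Let $R=r^{-2\kappa}$ and $\psi(h)=\chi(\delta_{1/R}h)K^a(g,h)$. By Lemma~\ref{lem:kernel}, we have $\|K^a(g,\cdot)-\psi\|_{L^1}\lesssim R^{-1}$ and $\|\psi\|_{W^{1,1}}\lesssim R^N$. The measure $\nu^a_{z'}$ is the image of $K^a(g,h)dh$ under $h\mapsto z'\cdot\delta_r(g^{-1}\be h)$. For $|h|\le2R$, this map equals $h\mapsto\bar z\cdot\delta_r\Psi(h)$, where
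\[
\Psi(h)=\delta_{1/r}\Theta\big(\bar z,z'\cdot\delta_r(g^{-1}\be h)\big)\in H\;.
\]
Apply Lemma~\ref{lem:group} with $(g_1,g_2,g_3)=(\delta_r\be,\delta_rg,\delta_r(g^{-1}\be h))$ and $s\asymp rR$. It shows that $\Psi-\mathrm{id}$ has $C^1$ norm $O(rR^{N+1})$ on $\{|h|\le2R\}$. On the support of $\psi$, the map $\Psi$ therefore agrees with a diffeomorphism of $H$ satisfying the same bound. By the change of variables formula,
\[
\|\Psi_*(\psi\,dh)-\psi\,dh\|_\TV\lesssim rR^{N+1}\|\psi\|_{W^{1,1}}\lesssim r^\kappa\;.\qedhere
\]
\end{proof}

\subsection{Asymptotically Brownian rough paths}

Let $\w$ be a random rough path on a standard Borel probability space, adapted to a filtration $(\FF_t)$. Fix $T>0$ and an event $\cA$. For large $k$ and $t\in[0,1]$, put
\[
t_k=T-4^{-k}\;,\qquad\w^k_t=\delta_{2^k}\w_{t_k,t_k+4^{-k}t}\;,\qquad\bg^k_t=\delta_{2^k}\Sig_{t_k,t_k+4^{-k}t}\;.
\]
Let $\PP_k$ be a regular conditional probability given $\FF_{t_k}$, with expectation $\E_k$.

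We consider three conditions on $\FF_{t_k}$-measurable variables $a_k\in\R^{d\times d}$ and $\epsilon_k,\Lambda_k\in[0,\infty)$, and on random variables $\sigma_k\in[0,1]$.
\begin{enumerate}[label=(\arabic*)]
\item\label{c1} Almost surely, $\E_k\|\w^k\|^p_{\var;[0,\sigma_k]}\le\Lambda_k$, $\PP_k[\sigma_k<1]\le\epsilon_k^2$, and $|a_k-a_{k-1}|\le\epsilon_k$.
\item\label{c2} Almost surely, for all $F\in C^\infty(G)$ which vanish on $\{\tm\ge1\}$ and have $\|F\|_{(p)}\le1$,
\[
\Big|\E_k\Big[F(\bg^k_{\sigma_k})-F(1)-\int_0^{\sigma_k}L^{a_k}F(\bg^k_t)\,dt\Big]\Big|\le\epsilon_k\;.
\]
\item\label{c3} Almost surely on $\cA$, we have $\sum_k\epsilon_k^2<\infty$ and $\sup_k\Lambda_k<\infty$, and $a_k$ eventually stays in a (random) compact subset of $\mathcal M$.
\end{enumerate}
In words, the rescaled signature nearly solves the martingale problem of a Brownian signature, with errors that are square-summable over the scales.

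\begin{theorem}\label{thm:criterion}
Suppose that conditions \ref{c1}--\ref{c3} can be satisfied for all integers $N,p\ge2$. Then $\w$ has the H\"ormander property at time $T$ on $\cA$.
\end{theorem}

\begin{proof}
\emph{Localisation.} Fix $y_*\in\HH_T$, use the notation of Section~\ref{subsec:free}, and take $p=Q+2N+1$. Let $Z$ solve the lifted equation on $[t_l,T]$, starting from $(t_l,Y_{t_l},0)$, or from $(t_l,0,0)$ if $Y$ has already exploded. If $Y$ exists on $[0,T]$ and $(T,Y_T,0)\in O$, then for all large $l$ the path $Z$ stays in $O$ and projects to $(t,Y_t)$. Countably many such neighbourhoods cover $\HH_T$. It therefore suffices to show that the law of $Z_T$ is absolutely continuous on $\cA\cap\{Z_T\in O\}$.

Fix a large integer $k_0\geq l$, a constant $\Lambda$, and a compact convex set $\mathcal M_0\subset\mathcal M$. For $k>k_0$, let $\Omega_k\in\FF_{t_k}$ be the event that
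\[
\sum_{i=k_0}^k\epsilon_i^2\le\frac12\;,\qquad\text{and}\qquad Z_{t_i}\in O\;,\ \ \Lambda_i\le\Lambda\;,\ \ a_i\in\mathcal M_0\quad\text{for }k_0\le i\le k\;.
\]
By~\ref{c3}, it suffices to show that the law $\mu$ of $Z_T$ on $\bigcap_k\Omega_k$ is absolutely continuous. We shall apply Proposition~\ref{prop:CZ} with $z_k=\overline{Z_{t_k}}$.

\emph{The approximating measures.} Let $\varphi$ be a smooth probability density supported in $(0,3/4)$, and let $\varphi_+(t)=4\varphi(4t-3)$. Write $Z^k_t=Z_{t_k+4^{-k}t}$ and
\[
\mu_k=\E\Big[\mathbf 1_{\Omega_k}\int_0^1\varphi(t)\,\nu^{a_{k-1}}_{Z^k_t}\,dt\Big]\;.
\]
By continuity of $Z$, the measures $\mu_k$ converge weakly to $\mu$. Their singular parts tend to zero, because $g\mapsto z\cdot g$ is a diffeomorphism near $1$ for $z\in O'$. Up to an error of mass $\PP[\Omega_k\setminus\Omega_{k+1}]$, which is summable,
\begin{equation}\label{eq:increment}
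\mu_{k+1}-\mu_k=\E\Big[\mathbf 1_{\Omega_k}\int_0^1\Big(\varphi_+(t)\,\nu^{a_k}_{Z^k_t}-\varphi(t)\,\nu^{a_{k-1}}_{Z^k_t}\Big)dt\Big]\;.
\end{equation}

\emph{The molecules.} The function $\Phi(t)=\int_0^t(\varphi_+-\varphi)$ has compact support in $(0,15/16)$. On $\Omega_k$, set $F_h(g)=\Phi(\tm(g))K^{a_k}(g,h)$ and
\[
\tilde\psi_k(h)=\int_0^{\sigma_k}\big(\varphi_+(t)K^{a_k}(\bg^k_t,h)-\varphi(t)K^{a_{k-1}}(\bg^k_t,h)\big)dt-F_h(\bg^k_{\sigma_k})\;.
\]
Then $\|\tilde\psi_k\|_{L^1}\le3$ and $\int\tilde\psi_k=\Phi(\sigma_k)-\Phi(\sigma_k)=0$. Let $\psi_k=\E_k\tilde\psi_k$. Since $L^{a_k}F_h=(\varphi_+-\varphi)K^{a_k}(\cdot,h)$,
\[
\psi_k(h)=\E_k\Big[\int_0^{\sigma_k}L^{a_k}F_h(\bg^k_t)\,dt-F_h(\bg^k_{\sigma_k})\Big]
+\E_k\int_0^{\sigma_k}\varphi(t)\,(K^{a_k}-K^{a_{k-1}})(\bg^k_t,h)\,dt\;.
\]
We have $F_h(1)=0$, and Lemma~\ref{lem:kernel} gives $\|F_h\|_{(p)}+\|\nabla_hF_h\|_{(p)}\lesssim\br h^{-Q-N-1}$. So~\ref{c2} bounds the first term and its gradient by a multiple of $\epsilon_k\br h^{-Q-N-1}$. The same bound holds for the second term, by~\ref{c1} and the bound on $\partial_aK^a$. Differentiation under $\E_k$ is justified by~\ref{c1}. Hence $\psi_k$ is a molecule of size $O(\epsilon_k)$.

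Suppose that $\sigma_k=1$ and $\|\w^k\|_{\var;[0,1]}\le2^{k\kappa/2}$. Then~\eqref{eq:euler} and Lemma~\ref{lem:transport} show that the time integral in~\eqref{eq:increment} is within $O(2^{-k\kappa})$ of $[\tilde\psi_k]_{z_k,2^{-k}}$ in total variation. By~\ref{c1}, the rest of $\Omega_k$ has probability at most $\E[\mathbf 1_{\Omega_k}\epsilon_k^2]+\Lambda2^{-k\kappa/2}$, which is summable. Since $z_k$ is $\FF_{t_k}$-measurable, this proves~\eqref{eq:CZ1}.

\emph{The centres.} On $\Omega_k$, the event $\{\sigma_k=1,\ \|\w^k\|^p_{\var;[0,1]}\le4\Lambda\}$ has $\PP_k$-probability at least $1/4$. On this event $\rho(z_k,Z_T)\lesssim2^{-k}$, by~\eqref{eq:euler} and Lemma~\ref{lem:group}. So~\eqref{eq:CZ2} holds with $\omega$ equal to four times the law of $Z_T$. Proposition~\ref{prop:CZ} completes the proof.
\end{proof}

\section{Density theorems}

\subsection{Stationary rough paths}\label{subsec:stat}

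Let $\Omega$ be the space of continuous paths $(X_t,\w_t,J_t)_{t\in\R}$, where $X$ takes values in a Polish space, $\w$ in the step-$2$ free nilpotent group over $\R^d$, and $J$ in a Euclidean space, with $\w_0=1$ and $J_0=0$. The shift $\theta_t$ translates time and recentres $\w$ and $J$. Let $\FF_0$ be generated by the path at times $t\le0$, and let $\FF_t=\theta_t^{-1}\FF_0$. The backward filtration is defined in the same way from the times $t\geq0$.

Fix a shift-invariant probability measure $\PP$. Suppose that $J$ has a coordinate $S$ such that $S_t-t$ is non-decreasing and $\E S_1<\infty$. We use $S$ as a clock in which the noise has bounded characteristics. Let $\tau$ be the inverse of $S$, which is strictly increasing and $1$-Lipschitz. A hat denotes the time change by $\tau$, so that $\hat\w_{s,t}=\w_{\tau_s,\tau_t}$ and $\hat\theta_s=\theta_{\tau_s}$. Set $\GG_s=\hat\theta_s^{-1}\FF_0$, $h_j=2^{-j}$, and
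\[
\QQ[F]=\E\int_0^1F\circ\theta_t\,dS_t\;,\qquad b=\liminf_{j\to\infty}\frac{-\tau_{-h_j}}{h_j}\in[0,1]\;.
\]
Thus $\QQ$ is the Palm measure of $dS$. It is finite, and it has the same shift-invariant null sets as $\PP$. We recall the standard properties that we need.

\begin{lemma}\label{lem:palm}
\begin{enumerate}[label=(\roman*)]
\item The flow $\hat\theta$ preserves $\QQ$. Moreover $\tau_s=\int_0^sb\circ\hat\theta_v\,dv$ and $\PP=b\,\QQ$.
\item Let $M$ be an $(\FF_t)$-martingale under $\PP$ with $d\tr\br M\le dS$. Suppose that $M$, $\br M$ and $I_{s,t}=\int_s^tw_{s,u}\otimes dM_u$ are given by the coordinates, compatibly with the shifts. Then under $\QQ$ the process $\hat M$ is a $(\GG_s)$-martingale with bracket $\br M_{\tau_s}$, and $\hat I_{0,s}=\int_0^s\hat w_{0,u}\otimes d\hat M_u$. The same holds for backward martingales and backward integrals.
\end{enumerate}
\end{lemma}

\begin{proof}
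For bounded $F$ we have $n\QQ[F]=\E\int_0^{S_n}F\circ\hat\theta_v\,dv$. Hence $n|\QQ[F\circ\hat\theta_s-F]|\le2|s|\sup|F|$ for all $n$, which proves invariance. The formula for $\tau$ is Lebesgue's differentiation theorem, and it gives $\QQ[bF]=\E\int_0^1F\circ\theta_t\,dt=\E F$.

For (ii), write $\QQ=\int_0^\infty(\hat\theta_v)_*(\mathbf 1_{\{\tau_v<1\}}\PP)\,dv$. Each $\tau_v$ is a bounded stopping time. So the claims hold under each measure in this mixture, by optional stopping and the invariance of It\^o integrals under continuous time changes. Martingale identities, and convergence in measure of Riemann sums, pass to the mixture. For backward martingales, use $\QQ=\int_0^\infty(\hat\theta_{-v})_*(\mathbf 1_{\{\tau_{-v}>-1\}}\PP)\,dv$.
\end{proof}

Let $\PP^0$ be a regular conditional probability of $\QQ$ given $\FF_0$, with expectation $\E^0$. Since $b$ is $\FF_0$-measurable, it is also one for $\PP$. From now on, $\|\cdot\|$ is the norm of $L^2(\QQ)$. We call a sequence $(\phi_j)$ of random variables
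\begin{itemize}
\item \emph{negligible} if $\sum_j\|\phi_j\|^2<\infty$;
\item \emph{nearly bounded} if $|\phi_j|$ is at most a constant plus a negligible sequence;
\item \emph{slowly varying} if $\sum_j\big(\|\phi_{j+1}-\phi_j\|^2+\sup_{0\le s\le h_j}\|\phi_j\circ\hat\theta_s-\phi_j\|^2\big)<\infty$.
\end{itemize}
Since $\PP\le\QQ$, a negligible sequence satisfies $\sum_j|\phi_j\circ\theta_{s_j}|^2<\infty$ $\PP$-a.s., for any deterministic times $s_j$. The next lemma is a variant of the square function estimate for ergodic averages, cf.~\cite{JKRW}.

\begin{lemma}\label{lem:avg}
Let $\phi$ be bounded and $\FF_0$-measurable. Put $\bar\phi_j=h_j^{-1}\int_0^{h_j}\phi\circ\hat\theta_s\,ds$ and $\phi_j=\E^0\bar\phi_j$. Then $(\bar\phi_j-\phi_j)$ is negligible, $(\phi_j)$ is slowly varying, and $\phi_j\to\phi$ $\QQ$-a.e.
\end{lemma}

\begin{proof}
In the spectral representation of the unitary group induced by $\hat\theta$, averaging over $[0,h]$ has multiplier $q(h\xi)$, where $q(u)=(e^{\mathrm iu}-1)/(\mathrm iu)$. For $|s|\le h$,
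\[
|q(h\xi)-q(h\xi/2)|+|(e^{\mathrm is\xi}-1)q(h\xi)|\lesssim\min(|h\xi|,|h\xi|^{-1})\;.
\]
So $(\bar\phi_j)$ is slowly varying. Since $\bar\phi_j\circ\hat\theta_{-h_j}$ is $\FF_0$-measurable, we have $\|\bar\phi_j-\phi_j\|\le\|\bar\phi_j-\bar\phi_j\circ\hat\theta_{-h_j}\|$, and the first two claims follow. Finally, $\bar\phi_j\to\phi$ a.e.\ by Lebesgue's differentiation theorem and stationarity.
\end{proof}

We now introduce the first two levels of the conditional expected signature:
\[
\beta_j=h_j^{-1/2}\,\E^0\hat w_{0,h_j}\;,\qquad b_j=h_j^{-1}\,\E^0\tau_{h_j}>0\;,\qquad A_j=h_j^{-1}\,\E^0\hat\W_{0,h_j}\;.
\]
Lemma~\ref{lem:avg} applies to $(b_j)$. We impose the following conditions on $\w$.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} For every $p\geq1$, the sequence $h_j^{-p/2}\E^0|\hat\w_{0,h_j}|^p$ is nearly bounded.
\item\label{B} The sequence $(\beta_j)$ is negligible, and $(A_j)$ is slowly varying.
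\item\label{C} There is a positive semi-definite random matrix $\Gamma$ such that $\Sym A_j\to b\Gamma/2$ $\PP$-a.s.
\end{enumerate}

\begin{proposition}\label{prop:stat}
Assume \ref{A}--\ref{C} and let $T>0$. Then, $\PP$-a.s., under $\PP^0$ the path $\w$ is a rough path with the H\"ormander property at time $T$ on $\{\det\Gamma\circ\theta_T>0\}$.
\end{proposition}

Let $R_j$ be one plus the $2/5$-H\"older norm on $[0,1]$ of $s\mapsto\delta_{h_j^{-1/2}}\hat\w_{h_js}$. Dyadic chaining gives
\[
R_j^p\lesssim1+\sum_{n\ge0}2^{-np/10}\sum_{0\le i<2^n}\big(h_{j+n}^{-p/2}|\hat\w_{0,h_{j+n}}|^p\big)\circ\hat\theta_{ih_{j+n}}\;.
\]
Under~\ref{A}, it follows that
\begin{equation}\label{eq:holder}
(\E^0R_j^p)_j\text{ is nearly bounded}
\end{equation}
for $p>10$, and hence for all $p$. In particular $\w$ is a rough path. The next lemma is a sewing argument. As in L\^e's stochastic sewing lemma~\cite{Le}, the gain comes from taking conditional expectations at midpoints.

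\begin{lemma}\label{lem:sewing}
Assume \ref{A} and \ref{B}, and fix $N$ and $p$. There is a negligible sequence $(\varepsilon_j)$ with the following property. Put $h=h_j$, $a=A_j/b_j$, $\sigma=\tau_h/h$ and $\bg_t=\delta_{h^{-1/2}}\Sig_{0,ht}$. Then, a.s., for all $F$ with $\|F\|_{(p)}\le1$,
\begin{equation}\label{eq:sewing}
\Big|\E^0\Big[F(\bg_\sigma)-F(1)-\int_0^\sigma L^aF(\bg_t)\,dt\Big]\Big|\le(1+|a|)(1+\varepsilon_j)\,\varepsilon_j\;.
\end{equation}
\end{lemma}

\begin{proof}
For $s\in[0,1]$, write $g_s=\bg_{\tau_{hs}/h}$ and $g_{s,t}=g_s^{-1}g_t$. With summation over $i,l\in\{1,\ldots,d\}$, define
\[
\Delta_{s,t}=U_iF(g_s)\,g^i_{s,t}+U_iU_lF(g_s)\,(g^{il}_{s,t}-a^{il}g^0_{s,t})\;,\qquad
\mathcal I_n=\E^0\sum_s\Delta_{s,s+2^{-n}}\;,
\]
where $s$ runs over the multiples of $2^{-n}$ in $[0,1)$. We have $|g_s|\lesssim R_j$ and $|g_{s,s+2^{-n}}|\lesssim2^{-n/2}R_{j+n}\circ\hat\theta_{hs}$. Put $W_{n,s}=R_j^q+R_{j+n}^q\circ\hat\theta_{hs}$, with $q=q(N,p)$ large. For $t=s+2^{-n}$, Taylor's formula along the one-parameter subgroup through $g_{s,t}$ gives
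\[
F(g_t)-F(g_s)-L^aF(g_s)\,g^0_{s,t}=\Delta_{s,t}+O(2^{-3n/2}W_{n,s})\;.
\]
By~\eqref{eq:holder}, the sequence $\mathcal W_j=\sum_n2^{-n/2}\avg_s\E^0W_{n,s}^2$ is nearly bounded, and in particular finite. Hence $\mathcal I_n$ converges to the conditional expectation in~\eqref{eq:sewing}. Moreover $\mathcal I_0=U_iF(1)\beta^i_j$, by the choice of $a$.

Let $u=s+2^{-n}$ and $t=u+2^{-n}$. By Chen's identity,
\begin{align*}
\Delta_{s,u}+\Delta_{u,t}-\Delta_{s,t}
={}&\big[U_lF(g_u)-U_lF(g_s)-U_iU_lF(g_s)g^i_{s,u}\big]\,g^l_{u,t}\\
&+\big[U_iU_lF(g_u)-U_iU_lF(g_s)\big]\,(g^{il}_{u,t}-a^{il}g^0_{u,t})\;.
\end{align*}
The two square brackets are $\GG_{hu}$-measurable, and they are $O(2^{-n}W_{n,s})$ and $O(2^{-n/2}W_{n,s})$ respectively. Given $\GG_{hu}$, the factors multiplying them have means $2^{-n/2}\beta_{j+n}\circ\hat\theta_{hu}$ and $2^{-n}(A_{j+n}\circ\hat\theta_{hu}-a\,b_{j+n}\circ\hat\theta_{hu})$. These countably many identities hold a.s.\ under $\PP^0$ and do not involve $F$. Write $\mm_j=(b_j,A_j)$ and
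\[
\mathcal Y_{n,u}=|\beta_{j+n}\circ\hat\theta_{hu}|+|\mm_{j+n}\circ\hat\theta_{hu}-\mm_j|\;.
\]
Since $A_j-ab_j=0$, we obtain
\[
|\mathcal I_n-\mathcal I_{n-1}|\lesssim(1+|a|)\,2^{-n/2}\avg_s\E^0[W_{n,s}\,\mathcal Y_{n,s+2^{-n}}]\;.
\]
By the Cauchy--Schwarz inequality, the sum over $n$ is at most a multiple of $(1+|a|)\mathcal W_j^{1/2}\mathcal Z_j$, where $\mathcal Z_j^2=\sum_n2^{-n/2}\avg_u\E^0\mathcal Y_{n,u}^2$. As $(\beta_j)$ is negligible and $(\mm_j)$ is slowly varying, $\sum_j\sup_u\|\mathcal Y_{n,u}\|^2\lesssim(n+1)^2$. So $(\mathcal Z_j)$ is negligible, and~\eqref{eq:sewing} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stat}]
Since $b>0$ $\PP$-a.s., it suffices to consider the events $\cA=\theta_T^{-1}\{\det\Gamma>0,\ b>2^{1-\ell}\}$ for $\ell\in\mathbb N$. Given $k$, set $j=2k-\ell$, so that $h_j=2^\ell4^{-k}$, and put
\[
a_k=(A_j/b_j)\circ\theta_{t_k}\;,\qquad\sigma_k=1\wedge\big(4^k\,\tau_{h_j}\circ\theta_{t_k}\big)\;.
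\]
We define $\PP_k$ by shifting $\PP^0$.

We first compare $\mm_j=(b_j,A_j)$ at the times $t_k$ and $T$. On $\cA$, the definition of $b$ gives $S_T-S_{t_k}\le h_j/2$ for all large $k$. In that case, we compare both values with $\mm_j\circ\hat\theta_s\circ\theta_T$ and average over $s\in[0,h_j/2]$, to get
\[
|\mm_j\circ\theta_{t_k}-\mm_j\circ\theta_T|^2\le\sum_{t\in\{t_k,T\}}\frac4{h_j}\int_0^{h_j}|\mm_j\circ\hat\theta_s-\mm_j|^2\circ\theta_t\,ds\;.
\]
The right-hand side has summable expectation, because $\PP\le\QQ$. At time $T$, the sequence $\mm_j\circ\theta_T$ a.s.\ has square-summable increments by~\ref{B}, and is bounded by~\ref{A}. The limits of $b_j\circ\theta_T$ and $\Sym A_j\circ\theta_T$ are given by Lemma~\ref{lem:avg} and~\ref{C}. Consequently, a.s.\ on $\cA$, the sequence $(a_k)$ is bounded and
\[
\sum_k|a_k-a_{k-1}|^2<\infty\;,\qquad\Sym a_k\to\tfrac12\Gamma\circ\theta_T\;,\qquad b_j\circ\theta_{t_k}\to b\circ\theta_T\;.
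\]

Once $b_j\circ\theta_{t_k}\ge2^{1-\ell}$, Chebyshev's inequality gives
\[
\PP_k[\sigma_k<1]\le4^\ell\,\big(\E^0|\tau_{h_j}/h_j-b_j|^2\big)\circ\theta_{t_k}\;,
\]
which is a.s.\ summable by Lemma~\ref{lem:avg}. The moments in~\ref{c1} are a.s.\ bounded in $k$ by~\eqref{eq:holder}. Finally, let $F$ vanish on $\{\tm\ge1\}$. Then the expression in~\ref{c2} is the left-hand side of~\eqref{eq:sewing} for the function $F\circ\delta_{2^{\ell/2}}$, shifted by $\theta_{t_k}$. Its supremum over $F$ is therefore bounded by an adapted sequence which is square-summable on $\cA$.

Thus \ref{c1}--\ref{c3} hold under $\PP$. These are countably many almost sure statements, and $\FF_0\subset\FF_{t_k}$ for large $k$. So they also hold under $\PP^0$, almost surely, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\subsection{Density for semimartingales}

Let $(M,B)$ be a continuous $\R^d\times\R^d$-valued process, indexed by $\R$, with stationary increments. Let $\FF_t$ be generated by its increments before time $t$. Suppose that $(M_t-M_0)_{t\geq 0}$ is a square-integrable martingale, and that the total variation of $B$ on $[0,1]$ is integrable. Let $\w$ be the Stratonovich lift of $w=M+B$, so that~\eqref{eq:RDE} is a Stratonovich equation.

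\begin{theorem}\label{thm:semi}
Let $T>0$. The left derivative $\Gamma_T$ of $\br M$ at $T$ exists a.s. Almost surely, conditionally on $\FF_0$, the rough path $\w$ has the H\"ormander property at time $T$ on $\{\det\Gamma_T>0\}$.
\end{theorem}

\begin{proof}
Take $J=(M,B,\br M,S)$ with $dS=dt+d\tr\br M+|dB|$. By Lemma~\ref{lem:palm}, under $\QQ$ the process $\hat M$ is a martingale, and its bracket and $\hat B$ are $1$-Lipschitz. So~\ref{A} follows from the Burkholder--Davis--Gundy inequality.

By Lebesgue's theorem and stationarity, $\tau$ and $\br{\hat M}$ have left derivatives at $0$, $\QQ$-a.e. The first is $b$. Call the second $\phi$. Then $\br{\hat M}_s=\int_0^s\phi\circ\hat\theta_v\,dv$, and $\Gamma_0=\phi/b$ exists $\PP$-a.s. With $\phi_j$ as in Lemma~\ref{lem:avg}, we have $|\beta_j|\le h_j^{1/2}$ and $A_j=\phi_j/2+O(h_j^{1/2})$. This gives~\ref{B} and~\ref{C} with $\Gamma=\Gamma_0$, and Proposition~\ref{prop:stat} applies.
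\end{proof}

\subsection{Density for symmetric diffusions}

We return to a strongly local, quasi-regular, symmetric Dirichlet form $\EE$ on $L^2(E,m)$. Let $(X,\PP^x)$ be its diffusion, with lifetime $\zeta$. Let $f=(f^1,\ldots,f^d)$ be quasi-continuous and locally in the domain. This means that $f$ agrees with an element of $D(\EE)^d$ on each set of a nest of finely open sets. Let $M$ be the martingale part of $f(X)$. We define $\Gamma(f)^{il}$ as the density of the $m$-absolutely continuous part of the energy measure $\mu_{\br{f^i,f^l}}$, which is the Revuz measure of $\br{M^i,M^l}$. A singular part is allowed.

The canonical lift of $f(X)$ is given, for $s\le t<\zeta$, by
\begin{equation}\label{eq:lift}
w_{s,t}=f(X_t)-f(X_s)\;,\qquad\W_{s,t}=\lim\sum_{[u,u']}\tfrac12(w_{s,u}+w_{s,u'})\otimes w_{u,u'}\;.
\end{equation}
The limit is over partitions of $[s,t]$ with vanishing mesh, in probability for every initial law that is absolutely continuous with respect to $m$.

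\begin{theorem}\label{thm:main}
The limit~\eqref{eq:lift} exists and has a version which is a rough path on $[0,\zeta)$. For every $T>0$ there is an $m$-null set $\mathcal N_T\subset E$ such that, under $\PP^x$ for every $x\notin\mathcal N_T$, the rough path $\w$ has the H\"ormander property at time $T$ on the event
\[
\{T<\zeta\;,\ \det\Gamma(f)(X_T)>0\}\;.
\]
\end{theorem}

We discuss some consequences before giving the proof.

\begin{remark}
Suppose that $X$ is conservative, $\det\Gamma(f)>0$ a.e., $Y$ does not explode, and $\HH_T=\R^e$. Then $Y_T$ has a density under $\PP^x$ for a.e.\ $x$. The exceptional set depends on neither the vector fields nor $y_0$. So for autonomous vector fields, any invariant law of $(X,Y)$ whose first marginal is absolutely continuous with respect to $m$ has an absolutely continuous second marginal.
\end{remark}

\begin{corollary}\label{cor:FV}
Let $\mathbf X^{a,x}$ be a Markovian rough path in the sense of~\cite{FV08,CO}. That is, it is the diffusion of the form $\int\sum a^{il}(U_iu)(U_lv)$ on a free nilpotent group of step at least $2$ over $\R^d$, where $a$ is measurable, symmetric, bounded and uniformly elliptic. For every starting point $x$ and every $T>0$, it has the H\"ormander property at time $T$ on the whole probability space.
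\end{corollary}

\begin{proof}
Let $f$ be the projection to the first level, so that $\Gamma(f)=2a$. A second-level coordinate $z^{il}$ satisfies $U_nz^{il}=f^i\delta_{nl}$, so its martingale part is $\int f^i(X)\,dM^l$. Its Lyons--Zheng decomposition shows that the second level of $\mathbf X$ is given by~\eqref{eq:LZ} below, and hence by~\eqref{eq:lift}. Higher levels are determined by Lyons' extension theorem. The process is conservative and has transition densities~\cite{FV08}, so it a.s.\ avoids any given null set at time $T/2$. Now use the Markov property at $T/2$, and Theorem~\ref{thm:main} with $y_0=Y_{T/2}$.
\end{proof}

The H\"ormander property is local in $Y$, so the corollary also applies to equations posed on a manifold, such as the orbits considered in~\cite{CO}.

\begin{corollary}\label{cor:EID}
For every $T>0$ and $m$-a.e.\ $x$, the image under $f$ of the measure $\mathbf 1\{\det\Gamma(f)>0\}\,\PP^x[X_T\in\cdot\,]$ is absolutely continuous. In particular, so is the image of $\mathbf 1\{\det\Gamma(f)>0\}\,m$, as was first proved in~\cite{EBM}.
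\end{corollary}

\begin{proof}
Take $V_0=0$, $V_i=\partial_i$ and $y_0=f(x)$. For the second claim, integrate over $x$, use symmetry, and let $T\downarrow0$.
\end{proof}

\begin{remark}
One cannot replace invertibility of $\Gamma(f)$ by the bracket condition for the fields $\sum\xi^iV_i$ with $\xi$ in the range of $\Gamma(f)(X_T)$. Indeed, let $X$ be Brownian motion on the Heisenberg group, so that $dX^3=\frac12(X^1dX^2-X^2dX^1)$. Let $f(x)=x$ and
\[
V_0=0\;,\qquad V_1=\partial_1+\tfrac12y^2\partial_3\;,\qquad V_2=\partial_2-\tfrac12y^1\partial_3\;,\qquad V_3=\partial_3\;.
\]
This weaker condition holds everywhere. However, $Y^3\equiv0$ if $y_0=(x^1,x^2,0)$.
\end{remark}

We first prove Theorem~\ref{thm:main} under the additional assumption that
\begin{equation}\label{eq:finite}
m(E)=1\;,\qquad X\text{ is conservative}\;,\qquad f\in D(\EE)^d\text{ is bounded}\;.
\end{equation}
Embed $E$ in a compact metric space, and let $X$ be the stationary process indexed by $\R$. By the decompositions of Fukushima and Lyons--Zheng~\cite[Thms.~5.2.2 and~5.7.1]{FOT}, the process $w-M$ has zero energy, and $\check M=2w-M$ is a backward martingale with the same bracket as $M$. Let
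\[
I_{s,t}=\int_s^tw_{s,u}\otimes dM_u\;,\qquad\check I_{s,t}=\int_s^tw_{u,t}\otimes d\check M_u\;,
\]
which are a forward and a backward It\^o integral. The sum in~\eqref{eq:lift} equals
\[
\tfrac12\sum w_{s,u}\otimes M_{u,u'}+\tfrac12\sum w_{s,u'}\otimes\check M_{u,u'}-\tfrac12\sum w_{u,u'}\otimes(w-M)_{u,u'}\;,
\]
and the last term tends to zero in $L^1$. So the limit exists, and it has the continuous version
\begin{equation}\label{eq:LZ}
\W=\tfrac12\big(I+w\otimes\check M-\check I\big)=\tfrac12\big(M\otimes w-I^\top+\check I^\top\big)\;.
\end{equation}
Chen's identity and the relation $\W+\W^\top=w\otimes w$ are inherited from the sums. The latter gives the second equality in~\eqref{eq:LZ}.

We apply Section~\ref{subsec:stat} with $S_t=t+\tr\br M_t$. The path $J$ consists of $S$, $M$, $\br M$, and the forward and backward integrals of $f(X)$ against $M$ and $\check M$. By the strong Markov property at the times $\tau_v$, the conditional law of $(X_t,M_t,S_t)_{t\ge0}$ under $\QQ$ given $\FF_0$ is its law under $\PP^{X_0}$. By Lemma~\ref{lem:palm}(ii), the other coordinates at positive times are $\QQ$-a.e.\ functions of these. Under $\QQ$, the point $X_0$ is distributed according to the Revuz measure $\hat m=m+\sum_i\mu_{\br{f^i}}$ of $S$. By the time change theorem~\cite[Thm.~6.2.1]{FOT}, the semigroup $P_s$ of $\hat X$ is symmetric on $L^2(\hat m)$, and each $f^i$ lies in the domain of its Dirichlet form, with unchanged energy.

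In the next three lemmas, all processes are run in the clock $S$ under $\QQ$, and we omit the hats on them. The brackets of $M$ and $\check M$ then have $1$-Lipschitz trace. We regard $\beta_j$ and $A_j$ as elements of $L^2(\hat m)$, whose inner product is $(\cdot,\cdot)$.

\begin{lemma}\label{lem:level1}
Let $v_j=h_j^{-1}\E^0|w_{0,h_j}|^2$. Then $(\beta_j)$ is negligible, $(v_j)$ and $(A_j)$ are nearly bounded, and the numbers $\kappa_j=\|v_j^{1/2}\beta_j\|$ are square-summable.
\end{lemma}

\begin{proof}
Let $c_s=P_sf-f$ and $h=h_j$, so that $\beta_j=h^{-1/2}c_h$. We have $\sum_j(1-e^{-\lambda h_j})^2/h_j\lesssim\lambda$ for $\lambda\geq0$. So the spectral theorem gives $\sum_j\|\beta_j\|^2\lesssim\sum_i\EE(f^i,f^i)$. It also gives $\|c_s\|\le\|c_h\|$ for $s\le h$.

By~\eqref{eq:LZ},
\[
A_j=\frac1{2h}\E^0[M_{0,h}\otimes w_{0,h}]+\gamma_j\;,\qquad\gamma_j=\frac1{2h}\E^0\check I_{0,h}^\top\;.
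\]
Now $\check I_{0,h}$ is the $L^2$ limit of the sums $\sum w_{u',h}\otimes\check M_{u,u'}$, and $\check M_{u,u'}$ is $\GG_{u'}$-measurable. By the Markov property, we can replace $w_{u',h}$ by $c_{h-u'}(X_{u'})$ without changing $\E^0$. The new summands are backward martingale differences, so their sum has squared norm at most $h\|c_h\|^2$. Hence $\|\gamma_j\|\le\|\beta_j\|/2$.

Since $\E^0|M_{0,h}|^2\le h$, we obtain $|A_j|\le\frac12v_j^{1/2}+|\gamma_j|$ and $v_j=2\tr A_j\le v_j^{1/2}+2\tr\gamma_j$. Thus $v_j+|A_j|\lesssim1+|\gamma_j|$. Finally, $|\beta_j|^2\le v_j$. Considering the cases $|\gamma_j|\le1$ and $|\gamma_j|>1$ separately, we find $v_j|\beta_j|^2\lesssim|\beta_j|^2+|\gamma_j|^2$.
\end{proof}

\begin{lemma}\label{lem:level2}
Conditions \ref{B} and \ref{C} hold, with $\Gamma=\Gamma(f)(X_0)$.
\end{lemma}

\begin{proof}
Let $h=h_j$ and $\DD_j(u)=(u,(1-P_h)u)$. Chen's identity gives
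\begin{equation}\label{eq:recursion}
A_{j-1}=\tfrac12(1+P_h)A_j+\eta_j\;,\qquad\eta_j=\tfrac12h^{-1/2}\,\E^0[w_{0,h}\otimes\beta_j(X_h)]\;.
\end{equation}
By symmetry, given $X_h$, the vector $h^{-1/2}w_{0,h}$ has mean $-\beta_j(X_h)$ and second moment $v_j(X_h)$. In particular $\|\eta_j\|\le\kappa_j$. For a matrix-valued $u\in L^2(\hat m)$, we write $u(X_0)=u(X_h)+(u(X_0)-u(X_h))$ and obtain
\begin{equation}\label{eq:eta}
\big|(\eta_j+\tfrac12\beta_j\otimes\beta_j,\,u)\big|\le\tfrac12\kappa_j\|u(X_0)-u(X_h)\|\le\kappa_j\DD_j(u)^{1/2}\;.
\end{equation}

Take $u=\frac12(1+P_h)A_j$. Its symmetric part is positive semi-definite, so $(\beta_j\otimes\beta_j,u)\ge0$. By the spectral theorem, $\|u\|^2\le\|A_j\|^2-\frac12\DD_j(A_j)$ and $\DD_j(u)\le\DD_j(A_j)$. Squaring~\eqref{eq:recursion} and using~\eqref{eq:eta}, we arrive at the energy inequality
\[
\|A_{j-1}\|^2\le\|A_j\|^2-\tfrac14\DD_j(A_j)+5\kappa_j^2\;.
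\]
By Lemma~\ref{lem:level1}, it follows that $\sum_j\DD_j(A_j)<\infty$. For $s\le h$ we have $\|A_j(X_s)-A_j(X_0)\|^2\le2\DD_j(A_j)$, and~\eqref{eq:recursion} gives $\|A_{j-1}-A_j\|\le\DD_j(A_j)^{1/2}+\kappa_j$. This proves~\ref{B}.

Let $\phi$ be the matrix of densities $d\mu_{\br{f^i,f^l}}/d\hat m$. By the Revuz correspondence, $\br M_s=\int_0^s\phi(X_v)\,dv$ and $b=(dm/d\hat m)(X_0)$. Hence $\phi(X_0)=b\,\Gamma(f)(X_0)$ $\PP$-a.s., and for~\ref{C} we must show that $\Sym A_j\to\phi/2$ a.e. We first prove convergence in $L^1(\hat m)$. The parallelogram law for $M$ and $\check M$ gives
\[
\|(w-M)_{0,h}\|^2=\|M_{0,h}\|^2-\|w_{0,h}\|^2=2h\sum_i\EE(f^i,f^i)-2(f,(1-P_h)f)=o(h)\;.
\]
Since $2\Sym A_j=h^{-1}\E^0[w_{0,h}\otimes w_{0,h}]$, this gives the convergence in $L^1$.

Let $\bar P_j=h_j^{-1}\int_0^{h_j}P_s\,ds$ and $\Pi_{j,n}=\prod_{j<i\le n}\frac12(1+P_{h_i})$. Iterating~\eqref{eq:recursion} gives
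\[
A_j=\Pi_{j,n}A_n+\sum_{j<i\le n}\Pi_{j,i-1}\eta_i\;.
\]
The operator $\Pi_{j,n}$ is a Riemann sum for $\bar P_j$. By the spectral theorem, their difference has norm at most $2^{j-n}$, and $\DD_i(\bar P_ju)\le2^{j-i}\|u\|^2$. Together with~\eqref{eq:eta}, this shows that
\[
\big\|\Pi_{j,i-1}\eta_i+\tfrac12\bar P_j(\beta_i\otimes\beta_i)\big\|\lesssim2^{(j-i)/2}\kappa_i\;.
\]
Letting $n\to\infty$, we conclude that the sequence
\[
\Sym A_j-\tfrac12\bar P_j\phi+\tfrac12\bar P_j\sum_{i>j}\beta_i\otimes\beta_i
\]
is negligible, and so tends to zero a.e. By Lemma~\ref{lem:avg}, $\bar P_j\phi\to\phi$ a.e. For any $n$, the upper limit of the norm of the last term is at most $\sup_j\bar P_j\sum_{i>n}|\beta_i|^2$. By the Hopf--Dunford--Schwartz weak type $(1,1)$ maximal inequality, this tends to zero in measure as $n\to\infty$. This proves~\ref{C}.
\end{proof}

\begin{lemma}\label{lem:moments}
Condition \ref{A} holds.
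\end{lemma}

\begin{proof}
We first show that, for all $p\geq1$, $h\le1$ and non-negative $u\in L^2(\hat m)$,
\begin{equation}\label{eq:operator}
\big\|\E^0[\,|\w_{0,h}|^p\,u(X_h)]\big\|\lesssim h^{p/2}\|u\|\;.
\end{equation}
The argument uses only the bound on the brackets, so we may rescale to $h=1$. Let $M^*=\sup_{s\le1}|M_{0,s}|$, $\check M^*=\sup_{s\le1}|\check M_{s,1}|$ and $R=1+M^*+\check M^*$. Then $|w_{s,t}|<R$ on $[0,1]$. Let $I^{(n)}$ be the integral $I_{0,1}$ stopped when $|w_{0,s}|$ reaches $n$, and let $I^*=\sup_{n\ge1}n^{-2}|I^{(n)}|$. Define $\check I^*$ in the same way, backwards from time $1$. Then $|I_{0,1}|\le4R^2I^*$ and $|\check I_{0,1}|\le4R^2\check I^*$. So~\eqref{eq:LZ} gives
\[
|\w_{0,1}|^p\lesssim\mathcal Z+\check{\mathcal Z}\;,\qquad\mathcal Z=(1+M^*+I^*)^{2p}\;,\quad\check{\mathcal Z}=(1+\check M^*+\check I^*)^{2p}\;.
\]
By the Burkholder--Davis--Gundy inequality, $\E^0|I^{(n)}|^{4p}\lesssim n^{4p}$, and hence $\mathcal Z^2$ has bounded conditional expectation given $X_0$. Likewise $\check{\mathcal Z}^2$ has bounded conditional expectation given $X_1$. For non-negative $u'\in L^2(\hat m)$, therefore,
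\[
\QQ[u'(X_0)|\w_{0,1}|^pu(X_1)]\lesssim\|u'(X_0)\mathcal Z\|\,\|u\|+\|u'\|\,\|\check{\mathcal Z}u(X_1)\|\lesssim\|u'\|\,\|u\|\;.
\]
This proves~\eqref{eq:operator}.

Now let $p\in4\mathbb N$. On the step-$2$ group, consider the polynomial $\varpi(w,\W)=1+(|w|^4+|\W|^2)^{p/4}$. Fix $j$ and $n=2^\ell$, and put $s_i=ih_{j+\ell}$ and $g_i=\delta_{h_j^{-1/2}}\w_{0,s_i}$ for $0\le i\le n$. We must show that $\varpi_j=\E^0\varpi(g_n)$ is nearly bounded. By~\eqref{eq:operator}, $\sup_j\|\varpi_j\|<\infty$.

Write $g_{i+1}=g_i\,\delta_{n^{-1/2}}\xi$, and expand $\varpi(g_{i+1})$ as a polynomial in $\xi$. The terms of degree one are linear in the first level of $\xi$. By the shuffle relation, the terms of degree two are linear in its second level. By Young's inequality, the terms of higher degree are $O(n^{-3/2}(\varpi(g_i)+\varpi(\xi)))$. We condition on $\GG_{s_i}$ and use Lemma~\ref{lem:level1}. This gives a non-negative negligible sequence $(\varepsilon_j)$ and a constant $C$, both independent of $n$, such that
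\[
\E^0\varpi(g_{i+1})\le\Big(1+\frac Cn\Big)\E^0\varpi(g_i)+Cn^{-3/2}P_{s_i}\varpi_{j+\ell}+\E^0[\varpi(g_i)\,\varepsilon_{j+\ell}(X_{s_i})]\;.
\]
For fixed $n$ and $i$, the last term is negligible by~\eqref{eq:operator}. Iterating in $i$, we get
\[
\varpi_j\le C'+C'n^{-1/2}\,\Pi_{j,j+\ell}\,\varpi_{j+\ell}+\varepsilon'_j\;,
\]
where $C'$ is independent of $n$, $(\varepsilon'_j)$ is negligible, and $\Pi_{j,j+\ell}=n^{-1}\sum_{i<n}P_{s_i}$ is a Markov operator. Choose $n$ with $C'n^{-1/2}\le1/2$. Then the bounded sequence $x_j=\|(\varpi_j-2C')_+\|$ satisfies $x_j\le\frac12x_{j+\ell}+\|\varepsilon'_j\|$. Hence $x_j\le\sum_{i\ge0}2^{-i}\|\varepsilon'_{j+i\ell}\|$, which is square-summable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under~\eqref{eq:finite}, the theorem follows from Lemmas~\ref{lem:level2} and~\ref{lem:moments} and Proposition~\ref{prop:stat}, because the law of $(X_t)_{t\ge0}$ under $\PP^0$ is $\PP^{X_0}$.

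We reduce the general case to this one. Almost surely on $\{T<\zeta\}$, the path $X_{[0,T]}$ lies in one of countably many finely open sets, on each of which $f$ agrees with a bounded element of $D(\EE)^d$. Both~\eqref{eq:lift} and $\Gamma(f)$ are local. So we may assume that $f\in D(\EE)^d$ is bounded.

By quasi-regularity, there is a bounded $\varrho\in D(\EE)$ which is strictly positive quasi-everywhere and has $\int\varrho^2dm=1$. Consider the Girsanov transform of $X$ by the stochastic exponential of $\int\varrho(X)^{-1}dM^\varrho$. By~\cite[Lem.~2.4, Thms.~2.5 and~2.6]{CFTYZ}, it is a conservative $\varrho^2m$-symmetric diffusion. Its Dirichlet space contains each $f^i$, and the energy measures are multiplied by $\varrho^2$. Hence it satisfies~\eqref{eq:finite}, with the same matrix $\Gamma(f)$. For $m$-a.e.\ starting point, the law of $X_{[0,T]}$ on $\{T<\zeta\}$ is absolutely continuous with respect to the transformed law. Both the limit~\eqref{eq:lift} and the H\"ormander property are preserved by such a change of measure.
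\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:kernel}}\label{app}

First let $a$ be the identity matrix. Let $q$ be the occupation measure $\int_0^\infty\PP[\bb^a_t\in\cdot\,]\,dt$. On $\{\tm>0\}$ it solves $(-U_0+\sum_{i\geq1}U_i^2)q=0$, so it has a smooth density there by H\"ormander's theorem~\cite{Hor}. Since $\tm(\bb^a_t)=t$ and the law of $\bb^a_t$ is weakly continuous in $t$, the restriction of $q$ to $\{\tm=t\}$ is the density of $\bb^a_t$ for every $t>0$.

Let $\mathcal B$ be a bounded open neighbourhood of $1$ on which $|\tm|<1/32$. The solutions of the same equation in $L^1(\mathcal B)$ form a Banach space of smooth functions. By the closed graph theorem, each map $u\mapsto U_\bi u(1)$ is bounded on this space. The equation is left-invariant, so for $1/16\le\tm(g)\le1$ and every $p$,
\[
|U_\bi q(g)|\lesssim\int_{g\mathcal B}q\le\int_0^2\PP[\bb^a_t\in g\mathcal B]\,dt\lesssim\br g^{-p}\;.
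\]
The last step uses that iterated Brownian integrals have moments of all orders. Coordinate derivatives are combinations of invariant vector fields with polynomial coefficients, and conversely. Hence $q$ and all its derivatives decay rapidly on this slab.

For general $a\in\mathcal M$, let $\varsigma=(\Sym a)^{1/2}$. Consider the graded automorphism of $G$ defined by
\[
U_i\mapsto\sum_l\varsigma^{il}U_l\quad(i\ge1)\;,\qquad U_0\mapsto U_0+\tfrac12\sum_{i,l}a^{il}[U_i,U_l]\;.
\]
It preserves $\tm$, is linear in exponential coordinates, depends smoothly on $a$, and maps the diffusion considered above to $\bb^a$. So the corresponding density $q^a$ and all its derivatives in $(a,g)$ decay rapidly on the slab, locally uniformly in $a$.

Finally, $K^a(g,h)=q^a(g^{-1}\be h)$. Left-invariant derivatives in $g$ and in $h$ become right- and left-invariant derivatives of $q^a$ respectively. The gradient $\nabla_h$ is a combination of left-invariant fields with coefficients $O(\br h^N)$. This gives the stated bounds. The equation $L^aK^a(\cdot,h)=0$ is Kolmogorov's backward equation. \qed

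\begin{thebibliography}{99}

\bibitem{ADGLMR} F.~Anceschi, H.~Dietert, J.~Guerand, A.~Loher, C.~Mouhot and A.~Rebucci, Poincar\'e inequality and quantitative De Giorgi method for hypoelliptic operators, arXiv:2401.12194.

\bibitem{ATT} J.~Azzam, X.~Tolsa and T.~Toro, Characterization of rectifiable measures in terms of $\alpha$-numbers, \emph{Trans. Amer. Math. Soc.} 373 (2020).

\bibitem{BC} V.~Bally and L.~Caramellino, Convergence and regularity of probability laws by using an interpolation method, \emph{Ann. Probab.} 45 (2017).

\bibitem{BHL} R.~F. Bass, B.~M. Hambly and T.~J. Lyons, Extending the Wong--Zakai theorem to reversible Markov processes, \emph{J. Eur. Math. Soc.} 4 (2002).

\bibitem{BH} N.~Bouleau and F.~Hirsch, Formes de Dirichlet g\'en\'erales et densit\'e des variables al\'eatoires r\'eelles sur l'espace de Wiener, \emph{J. Funct. Anal.} 69 (1986).

\bibitem{BBP} M.~Bramanti, L.~Brandolini and M.~Pedroni, On the lifting and approximation theorem for nonsmooth vector fields, \emph{Indiana Univ. Math. J.} 59 (2010).

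\bibitem{CF} T.~Cass and P.~Friz, Densities for rough differential equations under H\"ormander's condition, \emph{Ann. of Math.} 171 (2010).

\bibitem{CHLT} T.~Cass, M.~Hairer, C.~Litterer and S.~Tindel, Smoothness of the density for solutions to Gaussian rough differential equations, \emph{Ann. Probab.} 43 (2015).

\bibitem{CFTYZ} Z.-Q. Chen, P.~J. Fitzsimmons, M.~Takeda, J.~Ying and T.-S. Zhang, Absolute continuity of symmetric Markov processes, \emph{Ann. Probab.} 32 (2004).

\bibitem{CO} I.~Chevyrev and M.~Ogrodnik, A support and density theorem for Markovian rough paths, \emph{Electron. J. Probab.} 23 (2018), arXiv:1701.03002.

\bibitem{DR} A.~Debussche and M.~Romito, Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise, \emph{Probab. Theory Related Fields} 158 (2014).

\bibitem{DMMPR} G.~De~Philippis, A.~Marchese, A.~Merlo, A.~Pinamonti and F.~Rindler, On the converse of Pansu's theorem, arXiv:2211.06081.

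\bibitem{DPR} G.~De~Philippis and F.~Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016).

\bibitem{DH} H.~Dietert and J.~Hirsch, Regularity for rough hypoelliptic equations, arXiv:2209.08077.

\bibitem{EBM} S.~Eriksson-Bique and M.~Murugan, On the energy image density conjecture of Bouleau and Hirsch, arXiv:2510.13659.

\bibitem{FK} E.~B. Fabes and C.~E. Kenig, Examples of singular parabolic measures and singular transition probability densities, \emph{Duke Math. J.} 48 (1981).

\bibitem{FKP} R.~A. Fefferman, C.~E. Kenig and J.~Pipher, The theory of weights and the Dirichlet problem for elliptic equations, \emph{Ann. of Math.} 134 (1991).

\bibitem{FP} N.~Fournier and J.~Printems, Absolute continuity for some one-dimensional processes, \emph{Bernoulli} 16 (2010).

\bibitem{FV08} P.~Friz and N.~Victoir, On uniformly subelliptic operators and stochastic area, \emph{Probab. Theory Related Fields} 142 (2008).

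\bibitem{FV10} P.~Friz and N.~Victoir, \emph{Multidimensional Stochastic Processes as Rough Paths}, Cambridge University Press, 2010.

\bibitem{FOT} M.~Fukushima, Y.~Oshima and M.~Takeda, \emph{Dirichlet Forms and Symmetric Markov Processes}, 2nd ed., de Gruyter, 2011.

\bibitem{Hor} L.~H\"ormander, Hypoelliptic second order differential equations, \emph{Acta Math.} 119 (1967).

\bibitem{JKRW} R.~L. Jones, R.~Kaufman, J.~M. Rosenblatt and M.~Wierdl, Oscillation in ergodic theory, \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\bibitem{Kak} S.~Kakutani, On equivalence of infinite product measures, \emph{Ann. of Math.} 49 (1948).

\bibitem{Le} K.~L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020).

\bibitem{LMMNSZ} A.~Loher, C.~Mooney, C.~Mouhot, L.~Niebel, L.~Silvestre and Y.~Zhu, An Aleksandrov estimate for kinetic equations with rough coefficients, arXiv:2610.13921.

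\bibitem{LS} T.~Lyons and L.~Stoica, The limits of stochastic integrals of differential forms, \emph{Ann. Probab.} 27 (1999).

\bibitem{LZ} T.~Lyons and W.~Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988).

\bibitem{MR} Z.-M. Ma and M.~R\"ockner, \emph{Introduction to the Theory of (Non-Symmetric) Dirichlet Forms}, Springer, 1992.

\bibitem{Nakao} S.~Nakao, Stochastic calculus for continuous additive functionals of zero energy, \emph{Z. Wahrsch. Verw. Gebiete} 68 (1985).

\bibitem{RS} L.~P. Rothschild and E.~M. Stein, Hypoelliptic differential operators and nilpotent groups, \emph{Acta Math.} 137 (1976).

\bibitem{Yang} G.~Yang, A version of H\"ormander's theorem for Markovian rough paths, arXiv:2005.09192.

\end{thebibliography}

\end{document}
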